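\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ep}{\hfill$\square$\medskip}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}
\newcommand{\one}{{\bf 1}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
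\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Nature of the Spectral Transition for Random Quantum Walks on Nonamenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random quantum walks with i.i.d.\ phases, together with Anderson models, on Cayley graphs of nonamenable groups. We prove that their singular continuous spectrum is almost surely empty. This holds at all energies, for every irreducible coin or hopping term and every disorder with a bounded density. For a class of groups which contains all non-elementary hyperbolic groups and $SL_n(\Z)$, we prove moreover that the pure point regime is closed and the absolutely continuous regime is open, wherever the density of states is bounded below. On these groups a walk with uniform phases is therefore localized at the transition, and its return probability jumps there from a positive value to zero. The proofs use neither a tree recursion nor a small parameter.
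\end{abstract}

\section{Introduction}

A random quantum walk moves a particle along the edges of a graph by means of a fixed unitary coin and of frozen random phases. It is the discrete time counterpart of the Anderson model. Localization is known in one dimension, and near confining coins on $\Z^d$ and on graphs of bounded degree \cite{JM,J,JSW}. Hamza and Joye \cite{HJ} showed that on homogeneous trees some open sets of coins give pure point spectrum while others give absolutely continuous spectrum. For degrees $3$ and $4$ they also followed the transition along special families of coins. Their work leads to two questions about a general coin. Can a singular continuous phase lie between the two regimes? If not, is the transition sharp, and on which side do the critical coins lie?

The same questions arise for the Anderson model. On the Bethe lattice, Klein \cite{Kl} proved delocalization at weak disorder, Aizenman and Warzel \cite{AW1} found nearly complementary criteria for the two regimes, and Aggarwal and Lopatto \cite{AL} established mobility edges at large degree. These works rest on the recursion satisfied by the Green function of a tree. No such recursion is available on graphs with cycles such as the hyperbolic tilings, where a transition is observed numerically \cite{CMB}; for absolutely continuous spectrum on hyperbolic square lattices see Becker and Oltman \cite{BO}. On general graphs, Jak\v si\'c and Last \cite{JL1,JL2} separated the absolutely continuous spectrum from the singular one and proved that the latter is simple. Their theorems do not decide whether the singular spectrum is pure point.

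We treat quantum walks and Anderson models together. First, we prove that on every nonamenable group the singular continuous spectrum is almost surely empty, see Theorem \ref{main}. The energies then split into a deterministic pure point set and a deterministic absolutely continuous set, see Corollary \ref{dicho}. Second, we describe the transition on a large class of groups, listed in Proposition \ref{groups}. There the eigenvectors cannot spread out as the transition is approached, see Theorem \ref{uniform}. As a consequence, wherever the density of states is bounded below, localization holds on a closed set of parameters and absolutely continuous spectrum is stable under perturbations, see Theorem \ref{closed}. This applies to the Anderson model on every regular hyperbolic tiling, at any disorder strength. Third, we show that both regimes occur for the coined walk on any Cayley graph of a torsion free non-elementary hyperbolic group, and that the return probability jumps at the transition, see Section \ref{diagram}. A jump of this kind was predicted for the Bethe lattice in \cite{MF}.

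Our guide is the theorem of Benjamini, Lyons, Peres and Schramm that critical percolation on a nonamenable group has no infinite cluster \cite{BLPS}. A generalized eigenvector which is not square summable plays the role of an infinite cluster. We use mass transport as they do. The proof of Theorem \ref{main} borrows from Lyons and Schramm \cite{LS} the idea that a distant modification cannot affect a measurable observable. The proof of Theorem \ref{uniform} counts branch points in the manner of Burton and Keane \cite{BK}. What is new is the linear algebra which replaces connectivity in these arguments.

We do not locate the transition, and we prove no decay rate for eigenvectors near it. Theorem \ref{closed} is not proved for all nonamenable groups; the product of a tree with $\Z$, for instance, is covered by Theorem \ref{main} only. Nothing is claimed for $\Z^d$, for which see the recent preprints \cite{O1,O2}.

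The models are defined in the next section, and Section \ref{columns} gives two facts on the columns of the Green function. Sections \ref{nosc} and \ref{transition} prove the main results, and Section \ref{diagram} applies them to coined walks. Three proofs are deferred to the appendices.

\section{General Setup}\label{setup}

Let $\Gamma$ be a countably infinite group and $F$ a finite set. The set of sites is $X=\Gamma\times F$, on which $\Gamma$ acts by left multiplication, and $X_0=\{1\}\times F$. Fix a $\Gamma$-invariant set of ordered pairs of sites, each site belonging to finitely many pairs. An operator $A$ on $l^2(X)$ is {\em admissible} if it commutes with $\Gamma$, if its matrix elements vanish outside these pairs, and if it is {\em irreducible}: any two sites $x\neq y$ are joined by a chain $x=x_0,\dots,x_n=y$ with $A(x_{j+1},x_j)\neq0$.

Let $(\omega_x)_{x\in X}$ be i.i.d.\ with a bounded density $h$ on $\I$. We consider two cases:
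\begin{itemize}
\item[(U)] $\I=\T=\R/2\pi\Z$, $A$ is unitary, and $U_\omega=\mbox{diag}(e^{i\omega_x})A$;
\item[(H)] $\I=\R$, $A$ is self-adjoint, and $H_\omega=A+\mbox{diag}(\omega_x)$.
\end{itemize}
In each case $\cA$ denotes the set of admissible $A$, with the norm topology. It is locally compact. In case (H), changing the strength of the disorder amounts to rescaling $A$ and the energy.

Our main example is the coined walk. Here $F$ is a symmetric generating set of $\Gamma$ with $q$ elements, $C\in U(q)$, and
\be\label{coined}
A\,\delta_{(g,a)}=\sum_{b\in F}C_{ba}\,\delta_{(gb,b)} .
\ee
This operator is admissible whenever $C$ has no zero entry. For a free group it is the walk of \cite{HJ} with $q$ even. Their walk with $q$ odd is covered by taking for $\Gamma$ the group of words of even length. A regular hyperbolic tiling is covered by taking a torsion free subgroup of finite index of its symmetry group.

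\subsection{Spectral Criteria}

For $E\in\I$ and $0<\eta\leq1$ we put $R=(\Lambda-T)^{-1}$, where $\Lambda=\mbox{diag}(\lambda_x)$ and
\be
\lambda_x=e^{-i\omega_x},\ \ T=e^{-\eta-iE}A\ \ \mbox{in case (U)},\qquad
\lambda_x=\omega_x,\ \ T=E+i\eta-A\ \ \mbox{in case (H)}.
\ee
The $\lambda_x$ take values in $\bS$, the unit circle or the real line, and we also view $h$ as a function on $\bS$. Up to a phase, $R\delta_x$ equals $(1-e^{-\eta-iE}U_\omega)^{-1}\delta_x$, respectively $(H_\omega-E-i\eta)^{-1}\delta_x$. Let $\mu_x$ be the spectral measure of $\delta_x$, viewed as a measure on $\I$. Then $\eta\|R\delta_x\|^2/\pi$ is the Poisson integral of $\mu_x$, up to a factor tending to $1$ as $\eta\to0$.

For a finite set $B\subset X$ with complement $B'$, let $R'$ be the inverse of the compression of $\Lambda-T$ to $B'$. The Schur complement formula reads
\be\label{schur}
R_{BB}=(\Lambda_B-\Theta)^{-1},\qquad \Theta=T_{BB}+T_{BB'}R'\,T_{B'B},
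\ee
and $\Theta$ does not depend on $(\omega_v)_{v\in B}$. In case (U), $\Theta$ is a contraction because $T$ is one. In case (H), the entries of $R'$ have bounded moments of order $1/2$, see \cite{AM} or \cite[Chapter 8]{AW2}. In both cases $\Theta$ is tight, uniformly in $\eta$ and for $(A,E)$ in a compact set.

For $B=\{x\}$ we write $\sigma_x$ for $\Theta$, so that $R(x,x)=1/(\lambda_x-\sigma_x)$. The vector $R\delta_x/R(x,x)$ and the ratios $R(x,y)/R(x,x)$ do not depend on $\omega_x$. Neither does the {\em profile}
\be
p_x(u)=|R(u,x)|^2/\|R\delta_x\|^2,
\ee
which is a probability measure on $X$. The entries of $R$, $R'$ and $\Theta$ have finite limits as $\eta\to0$ for almost every $E$. We mark these limits with a superscript $0$.

Let $\mu_x^s$ be the singular part of $\mu_x$, and define a measure on pairs $(\omega,E)$ by
$$\nu_x=\P(d\omega)\,\mu^s_{x,\omega}(dE).$$
When $\sigma^0_x\in\bS$, let $\omega^x$ be the configuration obtained from $\omega$ by setting $\lambda_x=\sigma_x^0$. We recall two facts of rank one perturbation theory, see \cite{SW} and \cite[Section 10.2]{Si}. The integral of $\mu_x$ over $\omega_x$ against Lebesgue measure is Lebesgue measure. The singular part of $\mu_x$ is carried by $\{\sigma_x^0=\lambda_x\}$, and its absolutely continuous part by $\{\sigma^0_x\notin\bS\}$. Hence, for measurable $\Phi\geq0$,
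\be\label{avg}
\int\Phi\,d\nu_x=\int_\I dE\ \E\big[\one_{\{\sigma^0_x\in\bS\}}\,h(\sigma^0_x)\,\Phi(\omega^x,E)\big].
\ee
In particular,
\be\label{avg2}
\int\Phi\,d\nu_x\leq\|h\|_\infty\int_\I dE\ \E\,\Phi\qquad\mbox{if $\Phi$ does not depend on $\omega_x$.}
\ee

The Simon--Wolff sum and its normalized version are
\be
Y_x=\lim_{\eta\to0}\|R\delta_x\|^2\in(0,\infty],\qquad N_x=\limsup_{\eta\to0}\frac{\|R\delta_x\|^2}{|R(x,x)|^2}.
\ee
The first limit is the supremum over $\eta$ of $e^{-\eta}\|R\delta_x\|^2$, so $Y_x$ is lower semicontinuous in $(A,E)$. The quantity $N_x$ does not depend on $\omega_x$, and $Y_x=|R^0(x,x)|^2N_x$ almost everywhere. By dominated convergence, $N_x=1/\mu_x(\{E\})$ whenever $E$ is an atom of $\mu_x$.

Finally, we use mass transport in the following form. If $f\geq0$ and $f(gx,gy)=f(x,y)$ for all $g\in\Gamma$, then $\sum_{x\in X_0}\sum_{y\in X}f(x,y)=\sum_{y\in X_0}\sum_{x\in X}f(x,y)$.

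\section{Columns of the Green Function}\label{columns}

For a typical configuration, any two columns of $R$ are comparable on any given set.

\begin{lem}\label{compare}
Let $\cK\subset\cA$ be compact, $J\subset\I$ a bounded interval, $x,y\in X$ and $\eps>0$. There is $K<\infty$ such that, for all $A\in\cK$, $E\in J$, $\eta\in(0,1]$ and $S\subset X$,
\be\label{comp}
\P\big(|R(y,x)|<1/K\big)\leq\eps,\qquad \P\big(\|\one_SR\delta_y\|>K\|\one_SR\delta_x\|\big)\leq\eps .
\ee
The set $S$ may depend on $(\omega_v)_{v\neq y}$ and on auxiliary independent variables.
\end{lem}
\proof For $x=y$ this follows from the tightness of $\lambda_x-\sigma_x$, so let $x\neq y$. As $h$ is bounded, $\P(|\lambda_v-\zeta|<\delta)\leq c\delta$ for all $\zeta\in\C$. By induction on $n$, if $Q$ is a polynomial in $n$ of the $\lambda_v$, affine in each of them, and $a$ is the coefficient of their product, then
\be\label{multi}
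\P(|Q|<\delta^n|a|)\leq cn\delta .
\ee

We first show that the first bound in (\ref{comp}), for all $\eps$, implies the second. Give $\lambda_y$ independent values $\lambda^1,\dots,\lambda^n$, and let $R^j$ be the corresponding operators. The resolvent identity gives
$$R^1\delta_x-R^j\delta_x=(\lambda^j-\lambda^1)\,R^j(y,x)\,R^1\delta_y .$$
By exchangeability, with probability at least $1-1/n$ some $j\neq1$ satisfies $\|\one_SR^j\delta_x\|\leq\|\one_SR^1\delta_x\|$. For this $j$,
$$\|\one_SR^1\delta_y\|\leq\frac{2\,\|\one_SR^1\delta_x\|}{|\lambda^j-\lambda^1|\,|R^j(y,x)|}.$$
Choose $n$ large, and then bound the $n-1$ possible denominators from below.

Next suppose that $|A(y,x)|$ is bounded below on $\cK$. Let $B$ consist of $x$, $y$ and all sites paired with one of them, so that $\Theta(y,x)=T(y,x)$ in (\ref{schur}). By Cramer's rule, $\pm R(y,x)\det(\Lambda_B-\Theta)$ is the minor of $\Lambda_B-\Theta$ obtained by deleting row $x$ and column $y$. This minor is affine in each $\lambda_v$, $v\in B\setminus\{x,y\}$, and the coefficient of their product is $\pm T(y,x)$. The determinant is tight, so (\ref{multi}) gives the first bound, and hence the second.

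In general, by compactness we may assume that one chain from $x$ to $y$ has its matrix elements bounded below on $\cK$. Following this chain gives the second bound for deterministic $S$. The choice $S=\{y\}$, with the lower bound on $|R(y,y)|$, gives the first bound. The first step then allows random $S$. \ep

The lemma has two consequences. First, for almost every $(\omega,E)$ the numbers
\be
a_x(y)=R^0(x,y)/R^0(x,x)
\ee
are finite and non zero. We put $Z_x=\sum_y|a_x(y)|^2$. Second, for each $E$ the events $\{Y_x<\infty\}$, $x\in X$, coincide almost surely. By ergodicity they have probability $0$ or $1$, and we put
\be
\cL(A)=\{E\in\I\ :\ Y_x<\infty\ \mbox{almost surely}\}.
\ee

Under $\nu_x$, by contrast, all columns become parallel. This is a form of the simplicity of the singular spectrum \cite{JL2}.

\begin{lem}\label{parallel}
For all $x,y$ we have $\nu_y=|a_x(y)|^2\nu_x$. For $\nu_x$-almost every $(\omega,E)$ and all $y,o\in X$,
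\be
\lim_{\eta\to0}\|p_y-p_x\|_1=0,\qquad |a_x(o)|=|a_x(y)|\,|a_y(o)|,\qquad Z_x=1/\mu_x(\{E\})\in[1,\infty].
\ee
\end{lem}
\proof Let $\tilde R$ and $\tilde\lambda$ correspond to the value $\omega_x=0$. The resolvent identity gives
$$R\delta_y=\tilde R\delta_y+\frac{\tilde\lambda-\lambda_x}{\tilde\lambda-\sigma_x}\,\frac{R(x,y)}{R(x,x)}\,R\delta_x .$$
For almost every $E$, the quantity $\eta\|\tilde R\delta_y\|^2$ stays bounded and $\sigma_x^0\neq\tilde\lambda$. By (\ref{avg2}) the same is true $\nu_x$-almost everywhere. There we also have $\sigma^0_x=\lambda_x$ and $\eta\|R\delta_x\|^2\to\infty$. Hence
\be\label{par}
\|R\delta_y-a_x(y)R\delta_x\|=o(\|R\delta_x\|).
\ee
Since $a_x(y)\neq0$, the first limit follows.

The ratio of the Poisson integral of a complex measure to that of $\mu_x$ converges $\mu_x$-almost everywhere to the Radon--Nikodym derivative \cite[Section 2]{Ja}. So (\ref{par}) gives $d\mu_y/d\mu_x=|a_x(y)|^2$, $\mu_x^s$-almost everywhere. Exchanging $x$ and $y$ shows that $\mu_x^s$ and $\mu_y^s$ are equivalent. This gives the formula for $\nu_y$ and the product rule.

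Let $\psi(y)$ be the derivative with respect to $\mu_x$ of the spectral measure of the pair $(\delta_y,\delta_x)$. By (\ref{par}), $|\psi(y)|=|a_x(y)|$. The function $\psi$ solves the eigenvalue equation at $E$, and $\psi(x)=1$. If $Z_x<\infty$, it is an eigenvector, and $E$ is an atom of $\mu_x$. If $E$ is an atom, then $\mu_x(\{E\})\psi$ is the projection of $\delta_x$ on the eigenspace, so that $Z_x=1/\mu_x(\{E\})$. \ep

\section{Absence of Singular Continuous Spectrum}\label{nosc}

\begin{thm}\label{main}
Let $\Gamma$ be nonamenable. For every $A\in\cA$ and every bounded density $h$, the operator $U_\omega$, respectively $H_\omega$, has almost surely no singular continuous spectrum.
\end{thm}

\begin{cor}\label{dicho}
Under the same hypotheses, the spectrum is almost surely pure point on $\cL(A)$ and purely absolutely continuous on $\I\setminus\cL(A)$.
\end{cor}
\proof For $E\in\cL(A)$ we have $\eta\|R\delta_x\|^2\to0$ almost surely. By Fubini's theorem, the absolutely continuous part of $\mu_x$ almost surely vanishes on $\cL(A)$, and Theorem \ref{main} gives the first claim. By the same theorem, $N_x<\infty$ holds $\nu_x$-almost everywhere. For almost every $E\notin\cL(A)$, however, $N_x=\infty$ almost surely. So (\ref{avg2}) gives $\nu_x(E\notin\cL(A))=0$. \ep

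Here is the idea of the proof of Theorem \ref{main}. By nonamenability, distant sites $x$ and $y$ have nearly disjoint profiles. If the spectrum is singular continuous, we find a third site $o$, much farther away, which looks typical both in $\omega^x$ and in $\omega^y$. The columns of the Green function near $o$ then live on the profile of $x$ in the first configuration, and on that of $y$ in the second. This is impossible, because the two configurations differ by an operator of rank two.

In this section $A$ is fixed, and $\eta$ takes its values in $\{1/n:n\geq1\}$.

\subsection{Moving the Root}

We construct a transition kernel which preserves the measures $\nu_x$. It draws a site $u$ from $p_x$, and then draws a new root from the conditional law of the root given $u$. Put
\be
W_x(u)=\sum_{o\in X}|a_x(o)|^2p_o(u),\qquad \pi^x_u(o)=\frac{|a_x(o)|^2p_o(u)}{W_x(u)},\qquad k(x,o)=\sum_{u\in X}p_x(u)\pi^x_u(o).
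\ee
A function $\Phi(\omega,E,o)$ is called {\em covariant} if it is unchanged when $\omega$ and $o$ are translated together.

\begin{lem}\label{kernel}
The sums $W_x(u)$ are finite $\nu_x$-almost everywhere. For covariant $\Phi\geq0$,
\be\label{stat}
\sum_{x\in X_0}\int\sum_{o\in X}k(x,o)\,\Phi(\omega,E,o)\,d\nu_x=\sum_{o\in X_0}\int\Phi(\omega,E,o)\,d\nu_o .
\ee
For each $o$ we have $k(x,o)\to0$ as $\eta\to0$, $\nu_x$-almost everywhere on $\{Z_x=\infty\}$.
\end{lem}
\proof By Lemma \ref{parallel} and mass transport,
$$\sum_{u\in X_0}\int W_u(u)\,d\nu_u=\sum_{u\in X_0}\sum_{o\in X}\int p_o(u)\,d\nu_o\leq|F| .$$
Since $W_x=|a_x(y)|^2W_y$, all the $W_x(u)$ are finite. The same identity gives $k(x,o)\,\nu_x=k(o,x)\,\nu_o$, and (\ref{stat}) follows by mass transport.

For each $y$, the ratio $p_y(u)/p_x(u)$ tends to $1$ in probability when $u$ is drawn from $p_x$. Hence $\limsup k(x,o)\leq|a_x(o)|^2/\sum_{y\in B}|a_x(y)|^2$ for every finite $B\subset X$ containing $x$. Let $B$ increase to $X$. \ep

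\subsection{Comparing Two Roots}

Fix $c_0>0$ and a bounded interval $J$, and put
\be
\cS_x=\{(\omega,E)\ :\ E\in J,\ \ \sigma_x^0\in\bS,\ \ h(\sigma_x^0)\geq c_0,\ \ Z_x=\infty\}.
\ee
By (\ref{avg}), the image of $\one_{\cS_x}\,d\P\,dE$ under $\omega\mapsto\omega^x$ is at most $\nu_x/c_0$. On $\cS_x$ we define a probability measure on pairs of sites by
$$m_x(u,o)=p_x(u)\,\pi_u^x(o),\qquad\mbox{computed in the configuration $\omega^x$.}$$
The {\em overlap} of two profiles is $O(x,y)=\sum_u\sqrt{p_x(u)p_y(u)}$.

When the overlap is small, $m_x$ and $m_y$ are far apart in total variation. The next lemma shows that they nevertheless have a large part on which their ratio stays bounded as $\eta\to0$. It is proved in Appendix \ref{appA}.

\begin{lem}\label{robust}
Let $x\neq y$ and $\eps>0$. There is $K<\infty$ such that, for all small $\eta$,
$$\int_{\cS_x\cap\cS_y}\sum_{u,o}\Big(m_x\one_{\{m_x\leq Km_y\}}+m_y\one_{\{m_y\leq Km_x\}}\Big)d\P\,dE\ \geq\int_{\cS_x\cap\cS_y}\big(1-O(x,y)\big)\,d\P\,dE-\eps .$$
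\end{lem}

\subsection{Proof of Theorem \ref{main}}

Suppose that singular continuous spectrum occurs with positive probability. By Lemma \ref{parallel} and (\ref{avg}), we can choose $x_0\in X_0$, $c_0$ and $J$ so that
$$\alpha:=\int_J\P\big((\omega,E)\in\cS_{x_0}\big)^2\,dE>0 .$$
Put $c_1=\|h\|_\infty/c_0$. For covariant $\Phi$, write $\|\Phi\|=\sum_{o\in X_0}\int_J\E|\Phi(\omega,E,o)|\,dE$.

Nonamenability is used in the following form. For every $\eps>0$ there is a finitely supported probability measure on $\Gamma$ such that, if $g,g'$ are independent samples from it,
\be\label{kes}
\E\,O(gx_0,g'x_0)\leq\eps\qquad\mbox{for all $E$ and $\eta$.}
\ee
Indeed, $\Gamma$ acts freely on $X$, so its representation on $L^2(\Omega\times X)$ is a multiple of the regular one; here $\Omega$ is the probability space of the disorder. The unit vectors $\sqrt{p_{gx_0}}$ are the translates of $\sqrt{p_{x_0}}$. The left side of (\ref{kes}) is the squared norm of their average, which Kesten's criterion \cite{Ke} makes uniformly small.

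\medskip\noindent{\em Step 1: good sites.} Let $o=(g,a)$. Draw $g_1,g_2,g_3$ independently from a measure as in (\ref{kes}), put $o_i=gg_ix_0$, and replace $\omega_o$ by an independent copy. Call $o$ {\em good} at scale $\eta$ if, in this resampled configuration,
\be\label{good}
O(o_i,o_j)\leq\tfrac14\quad(i\neq j),\qquad p_{o_i}\big(\{u:p_{o_i}(u)>K_0\,p_o(u)\}\big)\leq\tfrac1{40}\quad(i=1,2,3).
\ee
Let $q_\eta(\omega,E,o)$ be the probability, given $\omega$, that $o$ is not good. It is covariant and does not depend on $\omega_o$.

By (\ref{kes}), the first condition can be given probability close to $1$. The second then has probability close to $1$ for large $K_0\geq1$. To see this, use Lemma \ref{compare} once with $S=\{u\}$, where $u$ is drawn from $p_{o_i}$, and once with $S=X$ and the two sites exchanged. The first use is allowed because $p_{o_i}$ does not depend on $\omega_{o_i}$. We fix these choices so that $c_1\|q_\eta\|\leq\alpha/20$ for all $\eta$. We also fix a sequence $\eta_n\to0$ along which $q_{\eta_n}$ has a weak-$*$ limit $q$ in $L^\infty$. Then $c_1\|q\|\leq\alpha/20$.

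\medskip\noindent{\em Step 2: two roots.} Put $\delta=\alpha/(800K_0)$. Draw $x=gx_0$ and $y=g'x_0$ according to (\ref{kes}), with $\eps=\delta/|J|$. For a given $\eta$, consider the measure on $(x,y,\omega,E,u,o)$
$$\M=\P(dx,dy)\,\one_{\{x\neq y\}}\one_{\cS_x\cap\cS_y}\,d\P\,dE\ m_x(u,o).$$
Define $\M'$ in the same way with $m_y$ in place of $m_x$. By Jensen's inequality, the average over $(x,y)$ of the measure of $\cS_x\cap\cS_y$ is at least $\alpha$. The pairs $x=y$ have overlap $1$, so they contribute at most $\delta$.

Apply Lemma \ref{robust} to the finitely many pairs $(x,y)$. After averaging, the two terms on its left side are equal by symmetry. Hence there is $K$ such that, for all small $\eta$, the set $\cC=\{m_x\leq Km_y\}$ satisfies
\be\label{mass}
\M(\cC)\geq\tfrac12(\alpha-2\delta-\alpha/10)\geq2\alpha/5,\qquad \one_\cC\,\M\leq K\,\M' .
\ee
Let $\Phi\geq0$ be covariant and independent of $\omega_o$. By (\ref{stat}) and (\ref{avg2}),
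\be\label{marg}
\int\Phi(\omega^x,E,o)\,d\M\leq c_1\|\Phi\|,\qquad \int\Phi(\omega^y,E,o)\,d\M'\leq c_1\|\Phi\| .
\ee

\medskip\noindent{\em Step 3: the site $o$ is good in both configurations.} Choose a covariant function $0\leq\tilde q\leq1$ with $c_1(1+K)\|q-\tilde q\|\leq\alpha/40$, which depends only on $E$ and on finitely many $\omega_v$, $v\neq o$. Then $\tilde q(\omega^x,E,o)=\tilde q(\omega^y,E,o)$ unless $o$ lies in a finite set determined by $x$ and $y$. By the last statement of Lemma \ref{kernel}, this exception has $\M$-measure at most $\alpha/40$ when $\eta$ is small.

We now fix such an $\eta$, and with it $\M$, $\M'$ and $\cC$. By (\ref{mass}) and (\ref{marg}),
$$\int q(\omega^x,E,o)\,d\M\leq\frac\alpha{20},\qquad \int_\cC q(\omega^y,E,o)\,d\M\leq\int q(\omega^x,E,o)\,d\M+\frac\alpha{20}\leq\frac\alpha{10}.$$
The same two formulas show that the measures involved are absolutely continuous. So these integrals are the limits of the corresponding integrals of $q_{\eta_n}$.

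Use the same auxiliary variables of Step 1 for $\omega^x$ and for $\omega^y$. Let ${\cal E}_n$ be the event that, at scale $\eta_n$, the site $o$ is good for both $\omega^x$ and $\omega^y$, and that $O(x,y)\leq1/(40K_0)$ in $\omega$. The last condition fails on a set of measure at most $40K_0\delta=\alpha/20$. Therefore
\be\label{pos}
\liminf_{n\to\infty}\M({\cal E}_n)\geq\frac{2\alpha}5-\frac\alpha{20}-\frac\alpha{10}-\frac\alpha{20}>0 .
\ee

\medskip\noindent{\em Step 4: contradiction.} We show that almost every point belongs to only finitely many ${\cal E}_n$, which contradicts (\ref{pos}). Suppose that ${\cal E}_n$ occurs, and work at scale $\eta_n$. Let $R_1$ and $R_2$ be the operators $R$ for the resampled versions of $\omega^x$ and $\omega^y$. These two configurations differ only at $x$ and $y$.

Put $S=\{u:p_x(u)\geq p_y(u)\}$, with the profiles taken in $\omega$. Both $p_x(S^c)$ and $p_y(S)$ are at most $O(x,y)\leq1/(40K_0)$. The profile $p_x$ is the same in $\omega$ and in $\omega^x$, and $p_o$ is unaffected by the resampling. So Lemma \ref{parallel} and (\ref{good}) give, for $R_1$ and large $n$,
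$$p_{o_i}(S^c)\leq\tfrac1{40}+K_0\,p_o(S^c)\leq\tfrac1{20}+o(1)<\tfrac1{12}.$$
Let $e_i=R_1\delta_{o_i}/\|R_1\delta_{o_i}\|$ and $v=\sum_ic_ie_i$. By (\ref{good}), $|\langle e_i,e_j\rangle|\leq1/4$ for $i\neq j$, so that $\|v\|^2\geq|c|^2/2$. On the other hand $\|\one_{S^c}v\|^2<|c|^2/4$ if $c\neq0$. Thus every non zero vector in the span of the $R_1\delta_{o_i}$ has more than half of its squared norm on $S$. In the same way, every non zero vector in the span of the $R_2\delta_{o_i}$ has more than half of its squared norm on $S^c$.

The three sites $o_i$ are distinct, so some combination $f\neq0$ of the $\delta_{o_i}$ satisfies $(R_1f)(x)=(R_1f)(y)=0$. Then $R_2f=R_1f$, and this non zero vector lies in both spans. This is the desired contradiction. \ep

\section{Localization at the Transition}\label{transition}

Call $S\subset\Gamma$ {\em large} if for every $\eps>0$ there are $g_1,\dots,g_n\in\Gamma$ such that each $u\in\Gamma$ satisfies $g_ju\in S$ for all but at most $\eps n$ indices $j$. We say that $\Gamma$ {\em has centers} if there are large sets $S_1,\dots,S_k$ and $M<\infty$ such that
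\be\label{centers}
\#\{g\in\Gamma\ :\ gu_i\in S_i\ \mbox{ for } i=1,\dots,k\}\leq M\qquad\mbox{for all } u_1,\dots,u_k\in\Gamma .
\ee
In a free group, take for $S_1,S_2,S_3$ the sets of words starting with three different letters. Then $g^{-1}$ must be the center of the tripod spanned by $u_1,u_2,u_3$. Further examples are verified in Appendix \ref{appB}.

\begin{prop}\label{groups}
The following groups have centers: acylindrically hyperbolic groups, which include the non-elementary hyperbolic groups; discrete Zariski dense subgroups of $SL_n(\R)$, $n\geq2$; and finite direct products of groups with centers.
\end{prop}

On such groups the singular spectrum consists of atoms whose size is controlled uniformly. The proof does not use Section \ref{nosc}. In particular it gives a second proof of Theorem \ref{main}, and hence of Corollary \ref{dicho}, for these groups.

\begin{thm}\label{uniform}
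Suppose that $\Gamma$ has centers. Let $\cK\subset\cA$ be compact, $J$ a bounded interval and $\eps>0$. There is $\delta>0$ such that, for all $A\in\cK$, $x\in X$ and Borel sets $I\subset J$,
\be\label{unif}
\E\,\mu_x^s\big(\{E\in I\ :\ \mu_x(\{E\})<\delta\}\big)\leq\eps\,|I| .
\ee
\end{thm}
\proof Let $x\in X_0$ and $\eps'>0$. We write $p(S)$ for $p(S\times F)$ when $S\subset\Gamma$.

Let $S$ be large, with $g_1,\dots,g_n$ chosen for $\eps'$. The average over $j$ of $p_x(g_j^{-1}S)$ is at least $1-\eps'$. By covariance, some $j$ satisfies $\E\,p_{g_jx}(S)\geq1-\eps'$, and then $p_{g_jx}(S)\geq1/2$ with probability at least $1-2\eps'$. Two applications of Lemma \ref{compare} give $p_x(S)\geq1/(2K^4)$ with probability at least $1-4\eps'$.

For a probability measure $p$ on $X$, put $b(p,g)=\prod_{i=1}^kp(g^{-1}S_i)$. Apply the above to each $S_i$, and decrease $\eps'$ by a factor $4k$. We obtain $\kappa>0$ such that
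\be\label{branch}
\P\big(b(p_x,1)<\kappa\big)\leq\eps'\qquad\mbox{for all } A\in\cK,\ E\in J,\ \eta\in(0,1].
\ee
On the other hand, (\ref{centers}) applied to $k$ independent samples from $p$ gives
\be\label{few}
\sum_{g\in\Gamma}b(p,g)\leq M .
\ee

Let $B\subset X$ be finite. The function $b(\cdot,1)$ is Lipschitz for the $l^1$ norm. So Lemma \ref{parallel} and dominated convergence give, as $\eta\to0$,
$$\int_{\{E\in I,\ b(p_x,1)\geq\kappa\}}\sum_{y\in B}|a_x(y)|^2\,d\nu_x\leq\sum_{y\in B}\nu_y\big(E\in I,\ b(p_y,1)\geq\kappa/2\big)+o(1).$$
For $y=gx'$ with $x'\in X_0$, covariance turns the summand on the right into $\nu_{x'}(E\in I,\ b(p_{x'},g)\geq\kappa/2)$. By (\ref{few}) and (\ref{avg2}), the sum is at most $2M|F|\,\|h\|_\infty|I|/\kappa$.

Since $p_x$ does not depend on $\omega_x$, we may combine (\ref{branch}) with (\ref{avg2}). Together with Markov's inequality this yields
$$\nu_x\Big(E\in I,\ \sum_{y\in B}|a_x(y)|^2>1/\delta\Big)\leq\|h\|_\infty\Big(\eps'+\frac{2M|F|\,\delta}{\kappa}\Big)|I| .$$
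Let $B$ increase to $X$ and use $Z_x=1/\mu_x(\{E\})$. Choosing first $\eps'$ and then $\delta$ gives (\ref{unif}). \ep

Let $\cD\subset\cA\times\I$ be the open set where the density of states is locally bounded below. That is, a point belongs to $\cD$ if it has a neighborhood $\cK\times J$ and a constant $n_0>0$ such that $\sum_{x\in X_0}\E\,\mu_x(I)\geq n_0|I|$ for all $A\in\cK$ and all Borel sets $I\subset J$. The next lemma, a version of Wegner's lower bound, is proved in Appendix \ref{appC}. It covers uniform phases, as well as uniform, Gaussian and Cauchy potentials.

\begin{lem}\label{dos}
In case (U), $\cD=\cA\times\T$ if $\inf h>0$. In case (H), if $h$ is bounded below on the compact subsets of an open interval $J_0$, then $\cD$ contains all $(A,E)$ with $E\in\sigma(A)+J_0$.
\end{lem}

\begin{thm}\label{closed}
Suppose that $\Gamma$ has centers. There is a relatively closed set $\cL^*\subset\cD$ with the following properties.
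\begin{itemize}
\item[i)] For each $A$, the spectrum is almost surely pure point on $\{E:(A,E)\in\cL^*\}$, and purely absolutely continuous on $\{E:(A,E)\in\cD\setminus\cL^*\}$.
\item[ii)] For every $(A,E)\in\cL^*$, the Simon--Wolff sums $Y_x$ are almost surely finite.
\end{itemize}
\end{thm}
\proof Let $\cL^*$ be the set of points of $\cD$ each neighborhood of which contains a set $\{A\}\times I$ with $I\subset\cL(A)$ and $|I|>0$. It is relatively closed. For each $A$, the set of $E\in\cL(A)$ with $(A,E)\in\cD\setminus\cL^*$ is Lebesgue null. By spectral averaging it almost surely carries no spectral measure. So i) follows from ii) and Corollary \ref{dicho}.

To prove ii), let $(A_0,E_0)\in\cL^*$, and take a compact neighborhood $\cK\times J$ and a constant $n_0$ as in the definition of $\cD$. Let $\delta$ be given by Theorem \ref{uniform} for $\eps=n_0/(2|F|)$. Suppose that $A\in\cK$, $I\subset\cL(A)\cap J$ and $|I|>0$. The spectrum on $I$ is singular, so (\ref{unif}) and (\ref{avg2}) give
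$$\frac{n_0}2|I|\leq\sum_{x\in X_0}\nu_x\big(E\in I,\ N_x\leq1/\delta\big)\leq\|h\|_\infty\sum_{x\in X_0}\int_I\P(N_x\leq1/\delta)\,dE .$$
Hence, for some $x\in X_0$ and a set of $E\in I$ of positive measure, $\P(N_x\leq1/\delta)\geq c:=n_0/(2|F|\,\|h\|_\infty)$. Moreover $\P(|R^0(x,x)|>t)=O(1/t)$ uniformly. So $\P(Y_x\leq L)\geq c/2$ at almost all these energies, with $L$ independent of $A$ and $I$.

Thus, for some $x\in X_0$, the point $(A_0,E_0)$ is a limit of points at which $\P(Y_x\leq L)\geq c/2$. As $Y_x$ is lower semicontinuous, Fatou's lemma gives the same inequality at $(A_0,E_0)$. By the zero--one law, $E_0\in\cL(A_0)$. \ep

\begin{rem}
The mobility edges are the boundary points of $\cL^*$ in $\cD$, and by ii) they lie on the localized side. Equivalently, if the Simon--Wolff sum diverges at one point $(A_0,E_0)\in\cD$, then the spectrum near $E_0$ is purely absolutely continuous for all $A$ near $A_0$.
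\end{rem}

\section{Spectral Diagram for Uniform Phases}\label{diagram}

We now consider case (U) with $h$ constant. The law of $U_\omega$ is then invariant under multiplication by a phase, so $\cL(A)$ is either $\T$ or empty. On any nonamenable group, Corollary \ref{dicho} therefore splits $\cA$ into two sets. On $\cA_{pp}$ the spectrum is almost surely pure point, and on $\cA_{ac}$ it is almost surely purely absolutely continuous. By Wiener's theorem, the mean return probability is
$$r_x(A)=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\E\,|\langle\delta_x,U_\omega^n\delta_x\rangle|^2=\E\int\mu_x(\{E\})\,d\mu_x(E).$$

\begin{cor}\label{jump}
If $\Gamma$ has centers, then $\cA_{pp}$ is closed and $\cA_{ac}$ is open. The function $r_x$ vanishes on $\cA_{ac}$, and has a positive lower bound on each compact subset of $\cA_{pp}$.
\end{cor}
\proof If $A_0$ is a limit of points of $\cA_{pp}$, then $\{A_0\}\times\T\subset\cL^*$. So $A_0\in\cA_{pp}$ by Theorem \ref{closed}. Theorem \ref{uniform} with $\eps=1/(4\pi)$ and $I=\T$ gives $r_x\geq\delta/2$ on a compact subset of $\cA_{pp}$. \ep

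Irreducibility cannot be dropped here. For $q=4$, the reducing coins of \cite{HJ} give pure point spectrum and accumulate at the identity, which gives absolutely continuous spectrum.

The coins without zero entries form a connected open dense subset of $U(q)$, since each condition $C_{ab}=0$ has codimension two. The next result thus shows that the transition described by Corollary \ref{jump} does take place.

\begin{prop}
Let $\Gamma$ be a torsion free non-elementary hyperbolic group, and $F$ any finite symmetric generating set not containing $1$. Then each of the two regimes of the walk (\ref{coined}) contains a non empty open set of coins.
\end{prop}
\proof {\em Localization.} The coin $C_0$ which maps $a$ to $a^{-1}$ decouples $X$ into blocks $e$ of two sites. If $\|C-C_0\|\leq\eps$, the matrix elements of $T$ between different blocks are at most $\eps$ in modulus. Fix a block $e_0$. Let $R'$ be the inverse of the compression of $\Lambda-T$ to a union of blocks, and $R''$ the same with the block $e\neq e_0$ removed. Then
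$$R'_{ee_0}=R'_{ee}\sum_{e'\neq e}T_{ee'}R''_{e'e_0}.$$
By (\ref{schur}) and (\ref{multi}), the average of $\|R'_{ee}\|^{1/4}$ over the two phases of $e$ is bounded, and $R''$ does not depend on these phases. Iterating gives $\E\|R_{ee_0}\|^{1/4}\leq c\,(c\,\eps^{1/4})^{d(e,e_0)}$ for small $\eps$, uniformly in $\eta$. Here $d$ is the distance in the graph of blocks, which has bounded degree. The bound is summable in $e$ when $\eps$ is small, and then $Y_x<\infty$ almost surely.

{\em Delocalization.} We adapt the spiral walk of \cite{HJ}. Choose $a,b\in F$ with $w=aba^{-1}b^{-1}\neq1$. No positive power of $w$ is conjugate to its inverse, so there is a homogeneous quasimorphism $\varphi$ with $\varphi(w)=1$ \cite{CF}. Let $C_1$ permute $F$ cyclically in the order $a,b,a^{-1},b^{-1},s_1,s_1^{-1},s_2,s_2^{-1},\dots$. In $qm$ steps this walk multiplies the position on the right by a fixed conjugate of $w^m$, depending on the initial coin state. So it increases $\varphi$ by $m+O(1)$.

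Regard $\varphi$ as a multiplication operator. For $n=qm$ large and $C=C_1$, we get $U_\omega^{-n}[\varphi,U^n_\omega]\geq2$. The function $\varphi$ has bounded increments along edges, so this operator is norm continuous in $C$, uniformly in $\omega$. It is therefore at least $1$ for $C$ near $C_1$. But its expectation in an eigenvector vanishes, as one sees by truncating $\varphi$ at $\pm L$ and letting $L\to\infty$. So there is no eigenvector, and the admissible coins near $C_1$ belong to $\cA_{ac}$. \ep

\appendix
\section{Proof of Lemma \ref{robust}}\label{appA}

Fix $E$ and $(\omega_v)_{v\neq x,y}$ outside a null set. The integrands are bounded, and monotone in $K$. By dominated convergence it suffices to prove the estimate for the integral over $(\lambda_x,\lambda_y)$, with $K$ and the threshold on $\eta$ depending on what has been fixed. We may assume that $\cS=\cS_x\cap\cS_y$ has positive conditional probability. An error $c\eps$, with $c$ absolute, is enough.

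\medskip\noindent{\em Reduction to polynomials.} Use (\ref{schur}) with $B=\{x,y\}$. Block inversion gives
$$R\delta_o=R'\delta_o+\Psi(\Lambda_B-\Theta)^{-1}b_o ,$$
where $\Psi:\C^2\to l^2(X)$, $b_o\in\C^2$ and $R'\delta_o$ do not depend on $\lambda_x,\lambda_y$. The vector $R'\delta_o$ vanishes on $B$, and the rows $\Psi(x)$, $\Psi(y)$ are $(1,0)$, $(0,1)$. Below, $\|\Psi\|$ is the Hilbert--Schmidt norm. The profiles $p_x$ and $p_y$ are the normalized squared moduli of $\Psi k_x$ and $\Psi k_y$, where
$$k_x=(\lambda_y-\Theta_{yy},\ \Theta_{yx})^T,\qquad k_y=(\Theta_{xy},\ \lambda_x-\Theta_{xx})^T .$$

Both $\omega^x$ and $\omega^y$ lie on the curve
$$(\lambda_x-\Theta^0_{xx})(\lambda_y-\Theta^0_{yy})=\Theta^0_{xy}\Theta^0_{yx}.$$
The right side is non zero because $a_x(y)$ and $a_y(x)$ are. We parametrize the curve by its second coordinate $s\in\C$. Then $\omega^x$ corresponds to $t=\lambda_y$, and $\omega^y$ to $t'=\sigma^0_y$, which is a M\"obius image of $\lambda_x$. The laws of $t$ and $t'$ have no atoms and do not depend on $\eta$.

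Up to factors independent of $o$, the numbers $a_x(o)$ and $a_y(o)$ are the values at $t$ and $t'$ of the affine function
$$\ell_o(s)=(s-\Theta^0_{yy})\,b^0_{o,1}+\Theta^0_{xy}\,b^0_{o,2}.$$
Along the curve, Cramer's rule gives $R\delta_o=P_o(s)/\Delta(s)$ with $P_o=\Delta g_o+\Psi\rho_o$. Here $g_o\in l^2(X)$, while $\Delta$ and $\rho_o$ are polynomials of degree at most $2$ with values in $\C$ and $\C^2$. The polynomial $\Delta$ does not depend on $o$.

Let $|\cdot|_*$ denote the Euclidean norm of the coefficients of a polynomial with values in a Hilbert space. By moving a multiple of $\Delta$ from $\Psi\rho_o$ to $\Delta g_o$, we may assume that both components of $\rho_o$ are orthogonal to $\Delta$. Then
\be\label{pyth}
|P_o(u)|_*^2=|\Delta|_*^2\,|g_o(u)|^2+|\Psi(u)\rho_o|_*^2,\qquad |P_o|_*^2=|\Delta|_*^2\,\|g_o\|^2+|\Psi\rho_o|_*^2 .
\ee
Put
$$f_s(o,u)=|\ell_o(s)|^2\frac{|P_o(u)(s)|^2}{\|P_o(s)\|^2},\qquad \bar f(o,u)=|\ell_o|_*^2\frac{|P_o(u)|_*^2}{|P_o|_*^2},\qquad \bar p(u)=\frac{|\Psi(u)|^2}{\|\Psi\|^2},$$
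and let $w_s(u)=\sum_of_s(o,u)$ and $\bar w(u)=\sum_o\bar f(o,u)$. On $\cS$ we have $m_x=p_xf_t/w_t$ and $m_y=p_yf_{t'}/w_{t'}$. The barred quantities do not depend on $\lambda_x,\lambda_y$, and we compare everything with them.

\medskip\noindent{\em Lower bounds.} Let $s$ be a random variable without atoms. Then, over all polynomials $P$ of degree at most $2$,
\be\label{remez}
\vartheta(\theta):=\sup_P\P\big(\|P(s)\|<\theta|P|_*\big)\to0\qquad\mbox{as }\theta\to0 .
\ee
Indeed, projecting on the largest coefficient reduces this to scalar polynomials, for which it follows by compactness.

Write $a\lesssim b$ if $\P(a>Kb)\to0$ as $K\to\infty$, uniformly in $u$, $o$ and small $\eta$. From now on $s$ stands for $t$ or $t'$. The $2\times2$ coefficient matrices of the affine functions $k_x$ and $k_y$ have invertible limits as $\eta\to0$. So (\ref{remez}) gives
\be\label{low}
\|\Psi\|\,|k_x|\lesssim\|\Psi k_x\|,\qquad \sup_u\frac{p_x(u)}{\bar p(u)}\lesssim1,\qquad \bar p(u)\lesssim p_x(u),\qquad \bar f(o,u)\lesssim f_s(o,u),
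\ee
and likewise with $y$ in place of $x$. Markov's inequality, applied to the $\bar f$-weighted proportion of sites $o$ with $Kf_s<\bar f$, then gives
\be\label{loww}
\bar w(u)\lesssim w_s(u).
\ee
Applied to finite partial sums, it also shows that $\bar w(u)<\infty$ for all $u$, since $w_t(u)<\infty$ almost everywhere on $\cS$.

\medskip\noindent{\em Upper bounds.} The obstacle to an upper bound on $w_s$ is that the denominator $\|P_o(s)\|$ may be small. Call $s$ {\em regular} if $|s|\leq1/\theta$ and $|\Delta(s)|\geq\theta|\Delta|_*$. Fix $\theta\in(0,1)$ so that $t$ and $t'$ are both regular with probability at least $1-\eps$. For regular $s$ and any $P$ of degree at most $2$, we have $\|P(s)\|\leq c_\theta|P|_*$ with $c_\theta=2\theta^{-2}$.

Put $\beta=\theta/(4c_\theta)$, and call $o$ {\em sensitive} if $|\Psi\rho_o|_*\geq\beta|P_o|_*$. If $o$ is not sensitive and $s$ is regular, then (\ref{pyth}) gives $\|P_o(s)\|\geq\theta|P_o|_*/2$.

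For sensitive $o$, let $\Pi_o$ be the sum of $\rho\rho^*$ over the coefficients $\rho\in\C^2$ of $\rho_o$, normalized to have trace one. By (\ref{pyth}),
$$\bar f(o,u)\geq\beta^2|\ell_o|_*^2\,\Psi(u)\Pi_o\Psi(u)^*/\|\Psi\|^2 .$$
Let $Q$ be the sum of $|\ell_o|_*^2$ over the sensitive sites. Taking $u=x$ and $u=y$ shows that $Q<\infty$. The matrix $\sum_o|\ell_o|_*^2\Pi_o$ has trace $Q$, so it dominates $Q\,\xi\xi^*/2$ for some unit vector $\xi\in\C^2$. For $\gamma>0$, put $\cU=\{u:|\Psi(u)\xi|\geq\gamma|\Psi(u)|\}$. Then
\be\label{key}
\bar w(u)\geq\tfrac12\beta^2\gamma^2Q\,\bar p(u)\qquad\mbox{for }u\in\cU .
\ee

We choose $\gamma$ as follows. We have $\|\one_{\cU^c}\Psi\xi\|\leq\gamma\|\Psi\|$. So by (\ref{low}), if $\gamma$ is small, then with probability at least $1-\eps$ the restrictions to $\cU^c$ of the unit vectors $\Psi k_x/\|\Psi k_x\|$ and $\Psi k_y/\|\Psi k_y\|$ are both within $\eps$ of multiples of $\one_{\cU^c}\Psi\xi^\perp$. On this event $\min(p_x(\cU^c),p_y(\cU^c))\leq O(x,y)+c\eps$, and hence
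\be\label{half}
p_x(\cU)+p_y(\cU)\geq1-O(x,y)-c\eps .
\ee

For $\theta'\leq\theta/2$, call $o$ {\em dark} for $s$ if $\|P_o(s)\|<\theta'|P_o|_*$. Let $w^d_s(u)$ be the contribution of the dark sites to $w_s(u)$. For regular $s$, only sensitive sites can be dark. Moreover $\sum_uf_s(o,u)=|\ell_o(s)|^2$. So (\ref{remez}) and (\ref{key}) give
\be\label{dark}
\E\Big[\one_{\{s\ {\rm regular}\}}\sum_{u\in\cU}\bar p(u)\frac{w_s^d(u)}{\bar w(u)}\Big]\leq\frac{2c_\theta^2\,\vartheta(\theta')}{\beta^2\gamma^2},
\ee
which tends to $0$ with $\theta'$. If $s$ is regular and $o$ is not dark, then $f_s\leq c_\theta^4\theta'^{-2}\bar f$.

\medskip\noindent{\em Conclusion.} We work on the event that $t$ and $t'$ are regular and $u\in\cU$. We regard $m_x$, $m_y$ and $\bar m=\bar p\,\bar f/\bar w$ as measures on $(\lambda_x,\lambda_y,u,o)$, restricted to this event and to $\cS$.

By (\ref{low}), there is $K_1$ such that $p_x\leq K_1\bar p$ for all $u$, with probability at least $1-\eps$. By (\ref{loww}) and (\ref{dark}) with $\theta'$ small, the dark sites then carry $m_x$-measure at most $\eps$. For the other sites we use $f_t\leq c_\theta^4\theta'^{-2}\bar f$ and (\ref{loww}). We obtain $K_2$ such that $m_x\leq K_2\bar m$ outside a set of $m_x$-measure at most $3\eps$.

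Under the unrestricted measure $\bar m$, the pair $(u,o)$ is independent of $(\lambda_x,\lambda_y)$. By (\ref{dark}) and the bound for sites which are not dark, the ratio $w_{t'}(u)/\bar w(u)$ is tight on our event. By (\ref{low}), so are $\bar p/p_y$ and $\bar f/f_{t'}$. Hence $\bar m\leq K_3m_y$ outside a set of $\bar m$-measure at most $\eps/K_2$, for some $K_3$.

Adding the irregular values of $t$ and $t'$, we find that the set where $u\in\cU$ and $m_x>K_2K_3m_y$ has $m_x$-measure at most $5\eps$. The same holds with $x$ and $y$ exchanged. Together with (\ref{half}), this proves the lemma. \ep

\section{Proof of Proposition \ref{groups}}\label{appB}

By \cite{Os}, an acylindrically hyperbolic group acts non-elementarily on a geodesic hyperbolic space, with a loxodromic element $\gamma$ having the following property. For a base point $z$ and every $r$, there is $L$ such that only finitely many group elements move both $z$ and $\gamma^Lz$ by at most $r$. The fixed points $\xi^\pm$ of $\gamma$ on the boundary have infinite orbits.

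Let $V$ be a neighborhood of a point $k_0\xi^+$, $k_0\in\Gamma$, in the union of the space and its boundary. Then $\{u:uz\in V\}$ is large. Indeed, choose $k_1,\dots,k_n$ such that the points $k_j^{-1}\xi^-$ have disjoint neighborhoods $V_j$. For large $m$, the element $g_j=k_0\gamma^mk_j$ maps the complement of $V_j$ into $V$. The same argument applies to $\xi^-$.

Let $\zeta\neq\xi^\pm$ be in the orbit of $\xi^+$. All triples close to $(\xi^-,\xi^+,\zeta)$ have their quasi-centers within some distance $r/2$ of $z$. Applying $\gamma^L$, all triples close to $(\xi^-,\xi^+,\gamma^L\zeta)$ have theirs within $r/2$ of $\gamma^Lz$. Define $S_1,\dots,S_4$ by small neighborhoods of $\xi^-,\xi^+,\zeta,\gamma^L\zeta$. If $g$ and $g'$ both belong to the set in (\ref{centers}), then $g'g^{-1}$ moves $z$ and $\gamma^Lz$ by at most $r$. This proves (\ref{centers}).

A Zariski dense subgroup of $SL_n(\R)$ contains a proximal element $\gamma$ \cite{GM}. Let $\xi$ be its attracting point in projective space, and $B$ its repelling hyperplane. By Zariski density, the orbit of $\xi$ contains a projective frame $\xi_0,\dots,\xi_n$, and $B$ has arbitrarily many translates in general position. Put $S_i=\{u:u\xi\in V_i\}$, where $V_i$ is a small neighborhood of $\xi_i$. These sets are large by the argument above, as a point is close to at most $n-1$ of these translates. Since $SL_n(\R)$ acts properly on projective frames and $\Gamma$ is discrete, (\ref{centers}) holds.

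For a product $\Gamma\times\Gamma'$, take the sets $S_i\times\Gamma'$ and $\Gamma\times S_j'$. \ep

\section{Proof of Lemma \ref{dos}}\label{appC}

Case (U) follows from spectral averaging. In case (H), write $E_0=e+t_0$ with $e\in\sigma(A_0)$ and $t_0\in J_0$. Choose $\gamma>0$ with $[t_0-4\gamma,t_0+4\gamma]\subset J_0$, and a finitely supported unit vector $\phi$ with $\|(A_0-e)\phi\|<\gamma/20$. Let $B$ be a finite set containing the supports of $\phi$ and of all $A\phi$, $A\in\cA$.

Fix $\omega$ outside $B$. For $v\in B$ write $\omega_v=t+s_v$, with one of the $s_v$ equal to $0$, and restrict to $|s_v|<\gamma/20$. Let $A$ and $z=E+i\eta$ be within $\gamma/20$ of $A_0$ and $E_0$. The function $\Phi(t)=\langle\phi,R\phi\rangle$ extends analytically to $\mbox{Im}\,t<0$, with positive imaginary part, and $\|R_{BB}\|\leq1/|\mbox{Im}\,t|$ there. Hence $\int_\R\mbox{Im}\,\Phi(t)\,dt\leq\pi$.

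At $t=t_0-i\gamma$ we have $R^{-1}\phi=-i\gamma\phi+\chi$, where $\chi$ is supported in $B$ and $\|\chi\|\leq\gamma/5$. This gives $\mbox{Im}\,\Phi(t_0-i\gamma)\geq4/(5\gamma)$. By Poisson's formula,
$$\int_{|t-t_0|<3\gamma}\mbox{Im}\,\Phi(t)\,dt\geq\pi\Big(\frac45-\frac1{10}\Big).$$
Integrating over the $s_v$ and the remaining variables, we get $\sum_{v\in B}\E\,\mbox{Im}\,R(v,v)\geq\E\,\mbox{Im}\,\Phi\geq c>0$, uniformly in $A$ and $z$. Use covariance and let $\eta\to0$. \ep

\end{document}
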